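# The Martin boundary in nonpositive curvature: isolated flats and counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the universal cover of a closed, non-flat manifold of nonpositive curvature. If $\dim X=3$, or if the metric is real analytic, we prove that the Martin and geometric compactifications of $X$ coincide if and only if $X$ has isolated flats. The "if" direction holds for smooth metrics in every dimension. In every dimension $n\ge3$ we give closed rank one manifolds for which the Martin kernel has no limit at a dense set of boundary points. This disproves the expected answer to a question of Yau.

## 1. Introduction

Throughout, $M=X/\Gamma$ is a closed connected smooth Riemannian manifold of nonpositive sectional curvature that is not flat, and $X$ is its universal cover. Write $\overline X=X\cup\partial X$ for the geometric compactification.

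The group $\Gamma$ is nonamenable [AB], so the bottom $\lambda_0$ of the spectrum of $-\Delta$ on $X$ is positive [Br]. Let $G$ be the Green function, fix $o\in X$, and put
$$K(x,y)=G(x,y)/G(o,y).$$
The Martin boundary consists of the limits of $K(\cdot,y_n)$ as $y_n$ leaves every compact set. The two compactifications *coincide* if the identity of $X$ extends to a homeomorphism between them.

### Previous results

The compactifications coincide in pinched negative curvature (Anderson–Schoen [AS]) and when $X$ is Gromov hyperbolic (Ancona [An]). Yau [Y] asked for the Martin boundary when $M$ has rank one. The expected answer has been $\partial X$; see the introductions of [CFL] and [Ji].

For rank one $M$, Ballmann–Ledrappier [BL] identified the Poisson boundary with $\partial X$. Ji's theorem [Ji] states that, in dimension 3, $K(\cdot,y)$ has a limit as $y\to\xi$ for a residual set of $\xi\in\partial X$, and that this limit vanishes on $\partial X\setminus\{\xi\}$. Cao–Fan–Ledrappier [CFL] give such a set in all dimensions, residual and of full harmonic and Patterson–Sullivan measure.

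There are related results for finitely supported random walks. Liu–Yang [LY] treat generic rays for groups with contracting elements. Dussaule–Gekhtman–Gerasimov–Potyagailo [DGGP], building on [GGPY], determine the Martin boundary for groups hyperbolic relative to virtually abelian subgroups. These results do not cover Brownian motion, whose Lyons–Sullivan discretization has infinite support.

### New results

A *flat* is a totally geodesic isometric copy of $\mathbb R^k$ in $X$, with $k\ge1$. The *parallel set* $P(E)$ of a flat $E$ is the union of the flats parallel to $E$. It is closed and convex and splits as $Y\times E$. We call $Y$ its *cross-section*. Closed $r$-neighbourhoods are denoted $N_r$.

Following Hruska–Kleiner [HK], $X$ has *isolated flats* if there is a $\Gamma$-invariant, possibly empty, family $\mathcal F$ of flats of dimension at least 2 such that:

- every flat of dimension at least 2 lies in a uniformly bounded neighbourhood of a member of $\mathcal F$;
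- for each $r$ there is $\varrho(r)$ with $\operatorname{diam}(N_r(F)\cap N_r(F'))\le\varrho(r)$ for all distinct $F,F'\in\mathcal F$.

In this case write $\xi\sim\eta$ if $\xi=\eta$ or if both points lie in $\partial F$ for one $F\in\mathcal F$. This is an equivalence relation on $\partial X$.

**Theorem A.** *If $X$ has isolated flats, the Martin and geometric compactifications coincide. Every $K_\xi=\lim_{y\to\xi}K(\cdot,y)$ is a minimal harmonic function, and $K_\xi(x)=O(G(x,o))$ as $x\to\eta$ whenever $\eta\not\sim\xi$. The function $K_\xi$ vanishes on all of $\partial X\setminus\{\xi\}$ exactly when $\xi\notin\bigcup_{F\in\mathcal F}\partial F$.*

The next theorem makes no assumption on flats.

**Theorem B.**

1. *Suppose $\lim_{y\to\xi}K(\cdot,y)$ exists for every $\xi\in\partial X$. Then the cross-section of the parallel set of any geodesic has subexponential growth: its 1-separated subsets of diameter at most $r$ have at most $e^{o(r)}$ points.*
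2. *If $z\in\Gamma\setminus\{1\}$ commutes with a nonabelian free subgroup of $\Gamma$, then $K(\cdot,y)$ has no limit as $y\to\xi=\lim_n z^no$.*

**Theorem C.** *Suppose that $\dim M=3$ or that the metric is real analytic. The following are equivalent.*

- *(i) The Martin and geometric compactifications coincide.*
- *(ii) $\lim_{y\to\xi}K(\cdot,y)$ exists for every $\xi\in\partial X$.*
- *(iii) $X$ has isolated flats.*

*In dimension 3 they are also equivalent to:*

- *(iv) $\Gamma$ has no subgroup $\mathbb F_2\times\mathbb Z$, where $\mathbb F_2$ is free of rank two.*

**Corollary D.**

1. *For every $n\ge3$ there is a closed rank one $n$-manifold for which $K(\cdot,y)$ has no limit at a dense set of points of $\partial X$. In dimension 3 this happens for every rank one manifold with a Seifert piece in its geometric decomposition.*
2. *For every closed real analytic rank one 3-manifold the two compactifications coincide.*

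Thus in Ji's setting there is a dichotomy. Without a Seifert piece, convergence holds at every boundary point and identifies the entire Martin boundary. With a Seifert piece, convergence fails somewhere in every nonempty open subset of $\partial X$.

We do not prove (ii)$\Rightarrow$(iii) for smooth metrics in dimension at least 4, and we do not describe the Martin boundary when (i) fails.

The proof of Theorem A follows the plan of [DGGP]: a relative Ancona inequality is combined with asymptotics of Ney–Spitzer type along flats. We prove both for Brownian motion. Theorem B rests on an occupation time bound, Lemma 2.2.

## 2. Preliminaries

The letters $c,C$ denote positive constants that may change. Rescale the metric so that $\Gamma o$ is 1-separated. Balls are closed, and $B_r=B(o,r)$. Let $W$ be Brownian motion with generator $\Delta$, and let $p_t$ be the heat kernel.

We use two standard consequences of cocompactness. First, there is a Harnack constant $b$ such that $|\nabla\log u|(x)\le b$ whenever $u>0$ solves $\Delta u=0$ or $\Delta u=-\lambda_0u/2$ on $B(x,1/2)$. Second, for each $r>0$, $G$ is bounded below by a positive constant on $\{d\le r\}$ and bounded above on $\{d\ge r\}$.

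Put $g_y=\min\{1,G(\cdot,y)\}$ and $g=g_o$. The function $g_y$ is superharmonic and is comparable to $G(\cdot,y)$ outside $B(y,1)$. It satisfies
$$g_y(x')\le Ce^{b\,d(x,x')}g_y(x),\qquad g_y(x)\ge ce^{-b\,d(x,y)}.$$
The superharmonic function $G(\cdot,y)$ is at least $cg(y)$ on $B_1$, and $W$ hits $B_1$ from $x$ with probability at least $cg(x)$. Hence
$$G(x,y)\ge c\,g(x)g(y).\tag{2.1}$$

Let $\sigma_0=0$ and $Z_i=W_{\sigma_i}$, where $\sigma_{i+1}$ is the first time after $\sigma_i$ at which $W$ is at distance 1 from $Z_i$.

**Lemma 2.1.** *There are $\beta>0$ and continuous functions $w_y$ such that, uniformly in $x$ and $y$,*
$$cg_y\le w_y\le C,\qquad w_y(x')\le Cw_y(x)\ \text{ if }d(x,x')\le1,\qquad \mathbb E_xw_y(Z_1)\le e^{-\beta}w_y(x).$$
*Consequently $\mathbb E_xg_y(Z_n)\le Ce^{-\beta n}$ and $g_y(x)\le Ce^{-\beta d(x,y)}$.*

*Proof.* Put $\lambda=\lambda_0/2$ and $w_y=(-\Delta-\lambda)^{-1}1_{B(y,1)}$. Its $L^2$ norm is uniformly bounded, so $w_y\le C$ by local elliptic estimates. Also $w_y\ge\int_{B(y,1)}G(\cdot,u)\,du\ge cg_y$. The second inequality follows from these bounds near $y$, and from Harnack's inequality elsewhere.

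Since $\Delta w_y\le-\lambda w_y$, Dynkin's formula gives
$$w_y(x)-\mathbb E_xw_y(Z_1)\ge\lambda\,\mathbb E_x\int_0^{\sigma_1}w_y(W_s)\,ds\ge cw_y(x).$$
Iterating gives the first consequence. The second follows because $G(x,y)=\mathbb E_xG(Z_n,y)$ for $n\le d(x,y)-1$. ∎

**Lemma 2.2.** *If $h>0$ is harmonic on $X$ and $S\subset B(x,R)\setminus B(x,2)$ is 1-separated, then*
$$\sum_{y\in S}G(x,y)h(y)\le CR\,h(x).$$

*Proof.* We may assume $R\ge2$. By Harnack's inequality the sum is at most $C\int_0^\infty I(t)\,dt$, where
$$I(t)=\int_{B(x,R+1)}p_t(x,y)h(y)\,dy.$$
We always have $I(t)\le h(x)$. For $t\ge1$ we have $p_t\le Ce^{-\lambda_0t}$, so Harnack's inequality and volume comparison give $I(t)\le e^{CR-\lambda_0t}h(x)$. Integrate the smaller of the two bounds. ∎

## 3. Proof of Theorem B

**Part 1.** By hypothesis and elliptic regularity, $V(x,y)=\nabla_x\log K(x,y)$ extends continuously to $\{(x,y)\in X\times\overline X:x\ne y\}$. The extension is $\Gamma$-equivariant. By cocompactness, for every $\varepsilon>0$ there is $\alpha\in(0,1)$ such that, for $x,y\in X$ and $\xi\in\partial X$,
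$$|V(x,y)-V(x,\xi)|\le\varepsilon\quad\text{if } d(x,y)\ge1/\alpha\text{ and }\angle_x(y,\xi)\le\alpha.\tag{3.1}$$

Let $Y\times\mathbb R$ be the parallel set of a geodesic with endpoints $\xi^\pm$, and put $h_\pm=K_{\xi^\pm}$. For $p\in Y$, the function
$$s\mapsto\log G\big((p,s),(p,t)\big)-\log h_+(p,s),\qquad 0\le s\le t-1,$$
has bounded derivative. By (3.1) this derivative tends to 0 uniformly as $t-s\to\infty$. Integrating gives, uniformly in $p$,
$$G\big((p,0),(p,t)\big)\,\frac{h_+(p,t)}{h_+(p,0)}=e^{o(t)}.\tag{3.2}$$

Fix $\varepsilon$ and the corresponding $\alpha$. Let $S\subset Y$ be 1-separated with diameter at most $r$, where $r\ge3$, and put $t=r/\alpha$. Let $p,q\in S$. At each point of the segment from $(p,t)$ to $(q,t)$, the angle between $(p,0)$ and $\xi^-$ is at most $\alpha$. So (3.1) and the symmetry of $G$ give
$$\frac{G((p,0),(q,t))}{G((p,0),(p,t))}\ge e^{-\varepsilon r}\,\frac{h_-(q,t)}{h_-(p,t)}.\tag{3.3}$$

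Choose $p\in S$ to minimize $h_+(p,t)h_-(p,t)$. Then (3.2) and (3.3) give, for every $q\in S$,
$$G\big((p,0),(q,t)\big)\,\frac{h_+(q,t)}{h_+(p,0)}\ge e^{-\varepsilon r-o(t)}\,\frac{(h_+h_-)(q,t)}{(h_+h_-)(p,t)}\ge e^{-\varepsilon r-o(t)}.$$
Sum over $q$ and apply Lemma 2.2 to obtain $|S|\le C(t+r)e^{\varepsilon r+o(t)}$. Hence $\log|S|\le\varepsilon r+o(r)$. Since $\varepsilon$ is arbitrary, Part 1 follows.

**Part 2.** Suppose that $h=\lim_{y\to\xi}K(\cdot,y)$ exists. Any $\gamma$ commuting with $z$ fixes $\xi$. Letting $y\to\xi$ in $K(\gamma x,\gamma y)=K(\gamma o,\gamma y)K(x,y)$ gives
$$h(\gamma x)=\chi(\gamma)h(x),\qquad \chi(\gamma)=h(\gamma o).$$
So $\chi$ is a homomorphism from the centralizer of $z$ to $\mathbb R_{>0}$. The commutator subgroup of a nonabelian free group contains $\mathbb F_2$. Hence the centralizer contains a group $H\cong\mathbb F_2$ on which $\chi=1$.

Since $G(o,z^{n-1}o)/G(o,z^no)=K(zo,z^no)\to\chi(z)$, we have
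$$G(o,z^no)\,\chi(z)^n=e^{o(n)}.$$

If $s$ is a free generator of $H$ or the inverse of one, then $K(s^{-1}o,y)\to1$ as $y\to\xi$. So $\xi$ has a neighbourhood $U$ with $G(o,sy)\ge\frac12G(o,y)$ for all such $s$ and all $y\in U\cap X$.

Let $|\gamma|$ be the word length in $H$. We have $d(\gamma z^no,z^no)=d(\gamma o,o)\le C|\gamma|$ and $d(o,z^no)\ge cn$. By angle comparison there is $\alpha>0$ such that $\gamma z^no\in U$ whenever $|\gamma|\le\alpha n$ and $n$ is large. Induction on $|\gamma|$ gives $G(o,\gamma z^no)\ge2^{-|\gamma|}G(o,z^no)$ for these $\gamma$. Therefore
$$\sum_{|\gamma|=\lfloor\alpha n\rfloor}G(o,\gamma z^no)\,h(\gamma z^no)\ge(3/2)^{\lfloor\alpha n\rfloor}e^{o(n)}.$$
By Lemma 2.2 the left side is $O(n)$, a contradiction. ∎

## 4. Geometry of isolated flats

In Sections 4–7, $X$ has isolated flats. We use the following results of [HK, Theorem 1.2.1, §3.1 and §5].

- The family $\mathcal F$ is locally finite and has finitely many $\Gamma$-orbits.
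- Each $F\in\mathcal F$ has a cocompact stabilizer. By Bieberbach's theorem, a subgroup $A\cong\mathbb Z^{\dim F}$ of $\Gamma$ therefore acts on $F$ as a lattice of translations.
- The components of the Tits boundary are the spheres $\partial F$ and isolated points.

Two points at Tits distance greater than $\pi$ are joined by a geodesic that bounds no flat half-plane. Geodesics with nearby endpoints then meet a fixed ball [Ba, §II.4 and Lemma III.3.1]. Hence, for $x_n,y_n\in X$,
$$x_n\to\xi,\quad y_n\to\eta,\quad \xi\not\sim\eta\quad\Longrightarrow\quad\text{all }[x_n,y_n]\text{ meet a fixed bounded set}.\tag{4.1}$$

**Lemma 4.1.** *There is $D>0$ such that the following hold for each $F\in\mathcal F$, with nearest point projection $\pi$.*

- *(a) If $y_n\to\eta\in\partial X$ and $\pi y_n$ is bounded, then $\eta\notin\partial F$.*
- *(b) If $\xi\in\partial F$, then $y_n\to\xi$ if and only if $\pi y_n\to\xi$.*
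- *(c) If $d(\pi x,\pi y)\ge D$, then $[x,y]$ meets $B(\pi x,D)$.*
- *(d) Every line with both endpoints in $\partial F$ lies in $N_D(F)$.*

*Proof.* There are finitely many orbits, so it suffices to treat one $F$. In (a), $\eta$ is the endpoint of a ray orthogonal to $F$, so $\eta\notin\partial F$.

We claim that $d(\pi y,[p,y])$ is bounded for $p\in F$ and $y\in X$. Otherwise, translating by $A$, we find $p_n,y_n$ with $\pi y_n$ bounded and $[p_n,y_n]$ leaving every bounded set. Along a subsequence, $p_n$ tends to a point of $\partial F$ and, by (a), $y_n$ tends to a point of $\partial X\setminus\partial F$. This contradicts (4.1).

By the claim, $\pi y_n\to\xi$ implies $y_n\to\xi$. The converse follows from this, (a) and compactness. This proves (b).

If (c) fails for every $D$, we find $x_n,y_n$ with $\pi x_n$ bounded, $\pi y_n$ tending to infinity, and $[x_n,y_n]$ leaving every bounded set. By (a) and (b), this again contradicts (4.1).

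A line as in (d) has bounded, hence constant, distance from $F$. Its projection is unbounded, so (c) gives (d). ∎

Put $L_0=\varrho(D+1)+1$. A point of a geodesic is *deep* if it is the midpoint of a subsegment of length $2L_0$ contained in $N_{D+1}(F)$ for some $F\in\mathcal F$. All other points, including endpoints, are *transition points* (compare [Hr]). By the choice of $L_0$, the flat $F$ is unique and is constant along any interval of deep points.

**Lemma 4.2.** *Let $x_n,y_n\in X$ converge to $\xi,\eta\in\partial X$. Then $\xi\not\sim\eta$ if and only if the segments $[x_n,y_n]$ have transition points forming a bounded sequence.*

*Proof.* Under either condition the segments meet a fixed bounded set. So every subsequence has a further subsequence converging to a line from $\xi$ to $\eta$.

If $\xi\sim\eta$, this line lies in some $N_D(F)$ by Lemma 4.1(d). Then the points of $[x_n,y_n]$ in any given bounded set are eventually deep.

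Conversely, suppose the transition points leave every bounded set along a subsequence. Then longer and longer pieces of the segments lie in sets $N_{D+1}(F_n)$. By local finiteness we may take $F_n=F$ constant. The limit line lies in $N_{D+1}(F)$, so $\xi\sim\eta$. ∎

For $\mu>0$, let $\delta$ be the *Floyd metric* on $X$, that is, the length metric with line element $e^{-\mu d(o,\cdot)}ds$. Note that $\delta\le d$. The next lemma is a version of Gerasimov's Floyd map theorem [Ge]. Its first step is the relative Rips condition of [Si].

**Lemma 4.3.** *There is $\mu>0$ such that any $\xi\not\sim\eta$ have open neighbourhoods $U,V$ in $\overline X$ with $\delta(U\cap X,V\cap X)>0$.*

*Proof.* We first find $D_1>0$ such that, for all $x,y,z\in X$, each transition point of $[x,y]$ is within $D_1$ of a transition point of $[x,z]$ or $[z,y]$.

If there is no such $D_1$, take a sequence of counterexamples and translate the offending points into a bounded set. Endpoints are transition points, so along a subsequence $x_n,y_n,z_n$ converge to boundary points $\xi,\eta,\zeta$. Lemma 4.2 gives $\xi\not\sim\eta$. Hence $\zeta\not\sim\xi$ or $\zeta\not\sim\eta$, and Lemma 4.2 gives a contradiction.

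Put $\mu=(\log2)/D_1$. Suppose that $d(x,y)\ge1$ and that $[x,y]$ has a transition point in $B_r$. Let $\alpha_0$ be a path from $x$ to $y$, of $\delta$-length $\ell$. Repeated bisection gives nested subpaths $\alpha_j$ of $\delta$-length $2^{-j}\ell$ such that the geodesic between the endpoints of $\alpha_j$ has a transition point in $B_{r+jD_1}$.

Let $j\ge1$ be the first index for which these endpoints are at distance less than 1. They then lie in $B_{r+jD_1+1}$. One of them is an endpoint of $\alpha_{j-1}$, whose Riemannian length is at least 1. Therefore
$$2^{1-j}\ell\ge e^{-\mu(r+jD_1+2)}=2^{-j}e^{-\mu(r+2)}.$$
So $\delta(x,y)\ge\frac12e^{-\mu(r+2)}$. By Lemma 4.2, $\liminf\delta(x_n,y_n)>0$ whenever $x_n\to\xi$, $y_n\to\eta$ and $\xi\not\sim\eta$. This is equivalent to the assertion. ∎

We fix this $\mu$ from now on.

## 5. A relative Ancona inequality

Let $\tau_R$ be the hitting time of $B_R$. Let $G_R$ be the Dirichlet Green function of $X\setminus B_R$, extended by zero. It is symmetric, and
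$$G(x,y)=G_R(x,y)+\mathbb E_x[G(W_{\tau_R},y);\tau_R<\infty].\tag{5.1}$$
The following is a Brownian analogue of the inequality of [GGPY].

**Proposition 5.1.** *For all $\delta_0,\varepsilon>0$ there is $R$ such that*
$$G_R(x,y)\le\varepsilon\,g(x)g(y)\quad\text{whenever }\delta(x,y)\ge\delta_0.$$
*Moreover,*
$$c\,g(x)g(y)\le G(x,y)\le C(\delta_0)\,g(x)g(y)\quad\text{whenever }\delta(x,y)\ge\delta_0.\tag{5.2}$$

*Proof.* Put $\eta_r=(r^2+1)e^{-\mu(r-1)}$, and take an integer $R$ with $2\sum_{r\ge R}\eta_r<\delta_0/2$. Let $Q(x,y)=G_R(x,y)/(g(x)g(y))$. We claim that, for integers $r\ge R$ and $x,y\in B_{r+1}$ with $\delta(x,y)\ge\delta_0/2$,
$$Q(x,y)\le\sup\{Q(x',y):x'\in B_r,\ \delta(x,x')\le\eta_r\}+\varepsilon_r,\tag{5.3}$$
where $\varepsilon_r=Ce^{2br-\beta r^2}$ and $C$ is independent of $R$.

This is trivial if $x\in B_r$. Otherwise run $W$ from $x$ until $\tau=\min\{\tau_r,\sigma_{r^2}\}$. Any point within distance 1 of the stopped path is joined to $x$ by at most $r^2+1$ geodesic segments. Each has length at most 1 and starts at distance at least $r$ from $o$. So such a point has $\delta$-distance at most $\eta_r$ from $x$.

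In particular the stopped path avoids $B(y,1)$, and $G_R(x,y)=\mathbb E_xG_R(W_\tau,y)$. By Lemma 2.1, the event $\{\tau<\tau_r\}$ contributes at most
$$C\,\mathbb E_xg_y(Z_{r^2})\le Ce^{-\beta r^2}\le\varepsilon_r\,g(x)g(y).$$
On $\{\tau=\tau_r\}$, write $G_R(W_\tau,y)=Q(W_\tau,y)g(W_\tau)g(y)$ and use $\mathbb E_xg(W_\tau)\le g(x)$. This proves (5.3).

Now let $\delta(x,y)\ge\delta_0$. Start from a ball containing both points, and apply (5.3) to each variable in turn, decreasing $r$ down to $R$. The Floyd distance between the two points stays at least $\delta_0/2$, and $Q$ vanishes on $B_R\times B_R$. Thus $Q(x,y)\le2\sum_{r\ge R}\varepsilon_r$, which is less than $\varepsilon$ for large $R$.

The lower bound in (5.2) is (2.1). For the upper bound take the $R$ corresponding to $\varepsilon=1$. If $y\notin B_{R+1}$, use (5.1), Harnack's inequality on $B_R$, and $\mathbb P_x(\tau_R<\infty)\le C_Rg(x)$. If $y\in B_{R+1}$, then $d(x,y)\ge\delta_0$ gives $G(x,y)\le Cg_y(x)\le C'g(x)g(y)$. ∎

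## 6. The Green function along a flat

Fix $F\in\mathcal F$ of dimension $k$, with projection $\pi$ and translation lattice $A$. Identify $F$ affinely with $\mathbb R^k$ so that $A=\mathbb Z^k$. This identifies $\partial F$ with the unit sphere $S^{k-1}$.

**Proposition 6.1.** *There are an injective map $\theta:S^{k-1}\to\mathbb R^k\setminus\{0\}$ and positive harmonic functions $h_v$ on $X$ with*
$$h_v(o)=1,\qquad h_v(ax)=e^{\theta(v)\cdot a}h_v(x)\quad(a\in A),$$
*such that $K(x,ay)\to h_v(x)$, locally uniformly in $(x,y)\in X\times X$, as $a\to\infty$ in $A$ with $a/|a|\to v$.*

The proof uses exponential tilting and renewal theory, as in Ney–Spitzer [NS] and Babillot [Bab].

*Proof.* **Step 1: an induced chain.** Let $N=N_R(F)$ and $\Omega=N\cap\pi^{-1}([0,1]^k)$, with $R$ chosen in Step 2. The normal exponential map of $F$ is a diffeomorphism. So $\Omega$ is compact and is the closure of its interior, and its $A$-translates tile $N$ up to null sets.

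Take a Poisson clock of rate $\kappa$, independent of $W$. Let $S$ be the first ring at which $W$ is in $N$, and put $Tf(x)=\mathbb E_x[f(W_S);S<\infty]$.

For $f\in C(\Omega)$ let $f_a=(f\circ a^{-1})1_{a\Omega}$. Define $T_a^{(n)}f=(T^nf_a)|_\Omega$ and $T_a=T^{(1)}_a$. By the Markov property and $A$-invariance, $T^{(n)}_a$ is the sum of $T_{a_1}\cdots T_{a_n}$ over $a_1+\dots+a_n=a$. Summing over all rings gives
$$\sum_{n\ge1}T_a^{(n)}f(x)=\kappa\int_\Omega G(x,ay)f(y)\,dy.\tag{6.1}$$

The function $u=Tf_a$ is bounded by $\|f\|_\infty$. By the Feynman–Kac formula it solves $\Delta u=\kappa1_N(u-f_a)$ on $X$. Elliptic estimates therefore show that $T_a$ is a compact operator on $C(\Omega)$.

Let $Jf$ be the constant function $\int_\Omega f$. Considering only the first ring of the clock, we get
$$T_a\ge c_0J\quad\text{for }a\in E_0:=\{0,e_1,\dots,e_k\},\tag{6.2}$$
for some $c_0>0$.

**Step 2: given $L>0$, we can choose $R$ and $\kappa$ so that $\|T_a\|\le Ce^{-L|a|}$.** Choose $L'$ with $L'd(p,ap)\ge L|a|$ for $p\in F$ and $a\in A$. Choose an integer $m$ with $\beta m\ge L'D$, and put $R=m+D+1$.

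Call $x$ *near* if $d(x,F)\le m+D$. Let $\phi(x)=\max\{\beta,L'm\}$ if $x$ is near, and $\phi(x)=\beta$ otherwise.

If $x$ is near, then $B(x,1)\subset N$, so $\mathbb P_x(S>\sigma_1)=\mathbb E_xe^{-\kappa\sigma_1}$. This tends to 0 uniformly as $\kappa\to\infty$. By Lemma 2.1 we can thus fix $\kappa$ so that, for all $x,y$,
$$\mathbb E_x[w_y(Z_1);S>\sigma_1]\le e^{-\phi(x)}w_y(x).$$
Hence
$$M_n=1_{\{S>\sigma_n\}}\,w_{ao}(Z_n)\exp\sum_{i<n}\phi(Z_i)$$
is a nonnegative supermartingale with $M_0\le C$.

Divide the steps of $Z$ into blocks of $m$. A block starting at a near point moves the projection by at most $m$ and contributes at least $L'm$ to the sum. Any other block moves the projection by less than $D$, by Lemma 4.1(c), and contributes at least $\beta m\ge L'D$. Thus
$$\sum_{i<n}\phi(Z_i)\ge L'\big(d(\pi Z_0,\pi Z_n)-m\big).$$

Suppose $Z_0\in\Omega$ and $W_S\in a\Omega$, and let $n$ satisfy $\sigma_n<S\le\sigma_{n+1}$. Then $Z_n\in N_1(a\Omega)$, so $M_n\ge ce^{L|a|}$. By the maximal inequality this has probability at most $Ce^{-L|a|}$, as required.

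Now choose $b'$ with $b\,d(p,ap)\le b'|a|$ for $p\in F$ and $a\in A$. It does not depend on $R$ or $\kappa$. Fix $L=b'+2$ and the corresponding $R,\kappa$.

**Step 3: twisted operators.** For $\zeta\in\mathbb C^k$ with $|\operatorname{Re}\zeta|<L$, put $\mathcal L_\zeta=\sum_ae^{\zeta\cdot a}T_a$. This is a holomorphic family of compact operators, and $\mathcal L_\zeta^n=\sum_ae^{\zeta\cdot a}T_a^{(n)}$.

For real $\theta$, the operator $\mathcal L_\theta$ is strongly positive by (6.2). By the Krein–Rutman theorem, its spectral radius $e^{\Lambda(\theta)}$ is an algebraically simple eigenvalue with an eigenfunction $\psi_\theta>0$, and the rest of the spectrum has smaller modulus. The spectral projection is $\Pi_\theta f=\nu_\theta(f)\psi_\theta$, where $\nu_\theta$ is a positive functional. Both $\Lambda$ and $\Pi$ extend holomorphically near real points.

Let $|\theta|\le L-1$ and $s\in[-\pi,\pi]^k$. Write
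$$\mathcal L_\zeta=\sum_ae^{\zeta\cdot a}\big(T_a-c_01_{E_0}(a)J\big)+c_0\Big(1+\sum_je^{\zeta_j}\Big)J.$$
The operators $T_a-c_01_{E_0}(a)J$ are positive, and
$$\Big|1+\sum_je^{\theta_j+is_j}\Big|\le1+\sum_je^{\theta_j}-c|s|^2.$$
So $|f|\le\psi_\theta$ implies $|\mathcal L_{\theta+is}f|\le e^{\Lambda(\theta)-c|s|^2}\psi_\theta$. Iterating,
$$\|\mathcal L_{\theta+is}^n\|\le Ce^{n\Lambda(\theta)-cn|s|^2}.\tag{6.3}$$
In particular $\operatorname{Re}\Lambda(\theta+is)\le\Lambda(\theta)-c|s|^2$ for small $s$. Hence $\Lambda$ has positive definite Hessian on $\{|\theta|\le L-1\}$.

By (6.1),
$$\sum_{n\ge1}e^{n\Lambda(\theta)}\psi_\theta(x)=\kappa\sum_ae^{\theta\cdot a}\int_\Omega G(x,ay)\psi_\theta(y)\,dy.$$
The right side is finite at $\theta=0$, by Lemma 2.1. It is infinite for $|\theta|>b'$, because $G(x,ay)\ge ce^{-b'|a|}$ on $\Omega\times\Omega$. Thus $\Lambda(0)<0$, and $\Lambda(\theta)\ge0$ for $|\theta|>b'$.

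It follows that $\mathcal C=\{|\theta|\le L-1:\Lambda(\theta)\le0\}$ is a smooth strictly convex body. It lies in $\{|\theta|\le b'\}$ and contains 0 in its interior. Let $\theta(v)\in\partial\mathcal C$ be the point with outer unit normal $v$. Then $\theta:S^{k-1}\to\partial\mathcal C$ is a homeomorphism. The support function $\ell(a)=\theta(a/|a|)\cdot a$ of $\mathcal C$ is $C^1$ away from 0, with gradient $\theta(a/|a|)$.

**Step 4: asymptotics.** Let $a\to\infty$ with $a/|a|\to v$. Put $\theta=\theta(a/|a|)$, $u=\nabla\Lambda(\theta)$ and $n_0=|a|/|u|$. Then $\Lambda(\theta)=0$ and $a=n_0u$. For $|\theta'|\le L-1$, Fourier inversion gives
$$e^{\theta'\cdot a}T_a^{(n)}=(2\pi)^{-k}\int_{[-\pi,\pi]^k}\mathcal L^n_{\theta'+is}\,e^{-is\cdot a}\,ds.\tag{6.4}$$

First take $\theta'=\theta+\eta$, where $|\eta|=n^{-1/2}$ and $\eta\cdot(a-nu)=n^{-1/2}|a-nu|$. Since $\Lambda(\theta+\eta)\le u\cdot\eta+C|\eta|^2$, (6.3) gives
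$$e^{\ell(a)}\|T_a^{(n)}\|\le Cn^{-k/2}e^{-c|n-n_0|/\sqrt n}.$$
Fix $B\ge1$. Treating separately the ranges $n<n_0/2$, $n_0/2\le n\le2n_0$ and $n>2n_0$, we obtain
$$n_0^{(k-1)/2}e^{\ell(a)}\sum_{|n-n_0|>B\sqrt{n_0}}\|T_a^{(n)}\|\le Ce^{-cB}+o(1).\tag{6.5}$$

Next let $n=n_0+t\sqrt{n_0}$ with $|t|\le B$. Let $u_v$ and $H_v$ be the gradient and Hessian of $\Lambda$ at $\theta(v)$. For $\zeta$ near $\theta(v)$ we have $\mathcal L_\zeta^n=e^{n\Lambda(\zeta)}\Pi_\zeta+O(e^{-cn})$. So for fixed $s$, Taylor expansion gives
$$\mathcal L^n_{\theta+is/\sqrt{n_0}}\,e^{-is\cdot a/\sqrt{n_0}}=e^{it\,u_v\cdot s-H_v(s,s)/2}\,\Pi_{\theta(v)}+o(1).$$
Use (6.4) with $\theta'=\theta$, rescale $s$, and dominate the integrand by (6.3). Uniformly in $|t|\le B$, this gives
$$n_0^{k/2}e^{\ell(a)}T_a^{(n)}=\varphi(tu_v)\,\Pi_{\theta(v)}+o(1),$$
where $\varphi$ is the centred Gaussian density with covariance $H_v$.

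The sum over these $n$ is a Riemann sum in $t$. Letting $B\to\infty$ and using (6.5), we obtain, for some $c_v>0$,
$$|a|^{(k-1)/2}e^{\ell(a)}\sum_{n\ge1}T_a^{(n)}\longrightarrow c_v\Pi_{\theta(v)}.\tag{6.6}$$

**Step 5: conclusion.** Put $\Phi_a(x,y)=|a|^{(k-1)/2}e^{\ell(a)}G(x,ay)$. By (6.1), (6.6) and Harnack's inequality, these functions subconverge locally uniformly on $X\times X$. Every limit $\Phi$ is positive and harmonic in each variable, and
$$\kappa\int_\Omega\Phi(x,y)f(y)\,dy=c_v\,\psi_{\theta(v)}(x)\,\nu_{\theta(v)}(f)\qquad(x\in\Omega,\ f\in C(\Omega)).$$
This determines $\Phi$ on $\Omega\times\Omega$. It also shows that $\Phi(x,y)\Phi(x',y')=\Phi(x,y')\Phi(x',y)$ when all four points are in $\Omega$.

By unique continuation for harmonic functions, applied to one variable at a time, $\Phi$ is unique and this identity holds throughout $X$. So $h_v(x)=\Phi(x,y)/\Phi(o,y)$ does not depend on $y$, and $K(x,ay)\to h_v(x)$ locally uniformly.

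Finally, for $a'\in A$ we have $G(a'x,ay)=G(x,(a-a')y)$ and $\ell(a)-\ell(a-a')\to\theta(v)\cdot a'$. Hence $\Phi(a'x,y)=e^{\theta(v)\cdot a'}\Phi(x,y)$. ∎

## 7. Proof of Theorem A

Let $\mathcal M_\xi$ be the set of limits of $K(\cdot,y_n)$ over sequences $y_n\to\xi$. These sets are nonempty, and their union is the Martin boundary. By Martin's representation theorem [An], each $h\in\mathcal M_\xi$ equals $\int h'\,d\nu(h')$ for a probability measure $\nu$ carried by the minimal functions in the Martin boundary.

**Step 1: localization.** Let $h\in\mathcal M_\xi$ and $\eta\not\sim\xi$. By Lemma 4.3, choose open neighbourhoods $U\ni\xi$ and $V\ni\eta$ with $\delta(U\cap X,V\cap X)\ge2\delta_0>0$. Let $\mathcal M(V)$ be the compact set of Martin boundary points that are limits of sequences in $V\cap X$. By (5.2):

- $h(x)\le Cg(x)$ if $\delta(x,U\cap X)\ge\delta_0$;
- $h'(x)\le Cg(x)$ for all $h'\in\mathcal M(V)$ if $\delta(x,V\cap X)\ge\delta_0$.

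The first statement gives $h=O(G(\cdot,o))$ near $\eta$.

Every $x\in X$ satisfies one of the two conditions. So the harmonic function $\int_{\mathcal M(V)}h'\,d\nu$, which is at most $h$, is at most $Cg$ everywhere. Since $g$ tends to 0 at infinity, this function vanishes. Thus $\nu(\mathcal M(V))=0$. In the same way $h\notin\mathcal M(V)$, since otherwise $h\le Cg$ everywhere.

Countably many such $V$ cover $\{\eta:\eta\not\sim\xi\}$. Therefore
$$\nu\text{ is carried by }\bigcup_{\xi'\sim\xi}\mathcal M_{\xi'},\qquad\text{and}\qquad\mathcal M_\xi\cap\mathcal M_\eta=\emptyset\ \text{ if }\xi\not\sim\eta.\tag{7.1}$$

**Step 2: points outside all $\partial F$.** For such $\xi$, the ray $[o,\xi)$ has transition points $p_j\to\xi$. Otherwise a subray would lie in some $N_{D+1}(F)$.

Choose $\gamma_j\in\Gamma$ with $\gamma_jp_j$ bounded. Pass to a subsequence so that $\gamma_jo\to\alpha$ and $\gamma_j\xi\to\omega$, with $\alpha,\omega\in\partial X$. Choose $z_j$ on the ray, so far beyond $p_j$ that $\gamma_jz_j\to\omega$. Lemma 4.2, applied to the segments $\gamma_j[o,z_j]$, gives $\alpha\not\sim\omega$. Take $U\ni\alpha$ and $V\ni\omega$ as in Lemma 4.3.

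Given $x\in X$, fix $j$ with $\gamma_jx,\gamma_jo\in U$ and $\gamma_j\xi\in V$. For $y$ close to $\xi$ we have $\gamma_jy\in V$, so (5.2) gives
$$C^{-1}\frac{g(\gamma_jx)}{g(\gamma_jo)}\le K(x,y)\le C\,\frac{g(\gamma_jx)}{g(\gamma_jo)}.$$
Here $C$ is independent of $x$ and $j$. Hence $h\le C^2h'$ for all $h,h'\in\mathcal M_\xi$. By (7.1), $\mathcal M_\xi$ contains a minimal function. It therefore consists of that function alone.

**Step 3: points of $\partial F$.** Let $y_n\to\xi\in\partial F$, and let $v\in S^{k-1}$ correspond to $\xi$. Choose $a_n\in A$ so that $y_n'=a_n^{-1}y_n$ has bounded projection to $F$. By Lemma 4.1(b), $a_n\to\infty$ and $a_n/|a_n|\to v$.

We show that $K(x,y_n)\to h_v(x)$ for each $x$. Passing to subsequences, we may assume that $y_n'$ converges in $\overline X$. If the limit is in $X$, Proposition 6.1 applies directly.

Otherwise the limit is in $\partial X\setminus\partial F$, by Lemma 4.1(a), while $a_n^{-1}x$ and $a_n^{-1}o$ converge to a point of $\partial F$. Let $\varepsilon\in(0,1)$. By Lemma 4.3, Proposition 5.1, (2.1) and (5.1), there is $R$ such that, for large $n$ and $x'\in\{x,o\}$,
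$$(1-\varepsilon)\,G(x',y_n)\le\int_{B_R}G(x',a_nu)\,d\omega_n(u)\le G(x',y_n).$$
Here $\omega_n$ is the hitting distribution of $B_R$ from $y_n'$. By Proposition 6.1, $G(x,a_nu)/G(o,a_nu)\to h_v(x)$ uniformly for $u\in B_R$. Letting $n\to\infty$ and then $\varepsilon\to0$ shows that $\mathcal M_\xi=\{h_v\}$.

By (7.1), the measure $\nu$ representing $h_v$ is carried by the functions $h_{v'}$, $v'\in S^{k-1}$. Evaluate the representation at $ao$ and at $(2a)o$. This shows that $e^{\theta(v')\cdot a}$ has mean $e^{\theta(v)\cdot a}$ and variance zero under $\nu$, for every $a\in A$. Since $\theta$ is injective, $\nu$ is the point mass at $h_v$. So $h_v$ is minimal.

**Step 4: conclusion.** Each $\mathcal M_\xi$ is now a single minimal function $K_\xi$. So the identity extends to a continuous surjection from $\overline X$ to the Martin compactification. It is injective, by (7.1) and the injectivity of $\theta$, and hence is a homeomorphism.

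The decay statement was proved in Step 1. It shows that $K_\xi$ vanishes on $\partial X\setminus\{\xi\}$ if $\xi$ lies in no $\partial F$. If $\xi\in\partial F$, then $K_\xi(ao)=e^{\theta(v)\cdot a}$ tends to infinity along an open hemisphere of directions in $\partial F$. Since $k\ge2$, this hemisphere contains points other than $\xi$. ∎

## 8. Proof of Theorem C

Theorem A gives (iii)$\Rightarrow$(i), and (i)$\Rightarrow$(ii) is immediate. For the remaining implications we use [HK, Theorems 1.2.1 and 1.2.3]. By these theorems, each of the following is equivalent to having isolated flats:

- Each component of the Tits boundary is an isolated point or a standard sphere.
- $\Gamma$ is hyperbolic relative to a family of virtually abelian subgroups of rank at least two.
- The parallel set of any geodesic in a maximal flat $F$ of dimension at least 2 lies in a bounded neighbourhood of $F$.

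Here *maximal* means not contained in a bounded neighbourhood of a flat of higher dimension. The last condition holds whenever the parallel set of every geodesic is a flat.

### Dimension three

Theorem B(2) gives (ii)$\Rightarrow$(iv). Assume (iv). The Tits criterion depends only on $X$, so we may suppose that $M$ is orientable.

By geometrization [AFW, Chapter 1], either $M$ is geometric, or it is cut by incompressible tori and Klein bottles into finite volume pieces modelled on $\mathbb H^3$ or $\mathbb H^2\times\mathbb R$. Since $M$ is aspherical and $\Gamma$ is nonamenable, in the first case the geometry is $\mathbb H^3$, $\mathbb H^2\times\mathbb R$ or $\widetilde{SL}_2$.

Pieces with either of the last two geometries are Seifert fibred over hyperbolic orbifolds, and their groups contain $\mathbb F_2\times\mathbb Z$. So by (iv) all pieces are hyperbolic.

If there are no cutting surfaces, $\Gamma$ is word hyperbolic and $X$ contains no flat plane. Otherwise $\Gamma$ is hyperbolic relative to the groups of the cutting surfaces, by Dahmani's combination theorem [Da, Theorem 0.1]. In both cases $X$ has isolated flats.

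### Analytic metrics

By Theorem B(1), it suffices to prove the following.

**Proposition 8.1.** *Let $X$ be real analytic. If the parallel set of every geodesic has a cross-section of subexponential growth, then every parallel set is a flat.*

A *subspace* means a complete connected totally geodesic submanifold of $X$. We use three standard facts.

- In the analytic case, the parallel set of every flat is a subspace [BGS, BS].
- A sequence of $d$-dimensional subspaces meeting a bounded set subconverges smoothly to a subspace. To see this, take convergent tangent spaces. Product splittings pass to the limit.
- If a subspace $E$ lies within bounded distance of a subspace $E'$, then $d(\cdot,E')$ is constant on $E$, by convexity. The projection then maps $E$ isometrically onto a parallel subspace inside $E'$ [BH, II.2.12].

*Proof.* Suppose the conclusion fails. Let $j\ge1$ be the largest dimension of a flat whose parallel set is not a flat, and let $Q=Y\times\mathbb R^j$ be such a parallel set. Then $d=\dim Q\ge j+2$, and
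$$\text{the parallel set of any flat of dimension greater than }j\text{ is a flat}.\tag{8.1}$$
Let $\mathcal Q$ be the set of limits of sequences of $\Gamma$-translates of $Q$. We show that $\mathcal Q$ contains a flat, and then that it cannot.

**Step 1: $\mathcal Q$ contains a flat.** The Hadamard manifold $Y$ lies in the cross-section of the parallel set of a line in $\mathbb R^j$. So $V(r)=\operatorname{vol}B_Y(y_0,r)$ grows subexponentially, for fixed $y_0\in Y$. The function $\rho=d(y_0,\cdot)$ on $Y$ is convex, and $\int_{B_Y(y_0,r)}\Delta\rho=V'(r)$.

Suppose there were $R,c>0$ with $\int_{B_Y(y,R)}\Delta\rho\ge c$ for all $y\in Y$. Integrating over $y\in B_Y(y_0,r)$ would give $V'(r+R)\ge c'V(r)$. Then $V(r+R+1)\ge(1+c')V(r)$, which forces exponential growth. So there are $y_n\in Y$ with $\int_{B_Y(y_n,n)}\Delta\rho\to0$.

Translate the points $y_n$ into a bounded set by elements of $\Gamma$, and pass to a subsequence. The translates of $Q$ converge to some $Y'\times\mathbb R^j\in\mathcal Q$. The functions $\rho-\rho(y_n)$ converge to a convex function on $Y'$ that is harmonic in the sense of distributions, and hence smooth. It is nonconstant, because it increases at unit speed along a ray.

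Its Hessian is nonnegative with trace zero, so it vanishes. Therefore $Y'$ splits off a line. Thus $Y'\times\mathbb R^j$ lies in the parallel set of a $(j+1)$-flat, and is a flat by (8.1).

**Step 2: $\mathcal Q$ contains no flat.** Suppose it does. Among the flats $Q_0\in\mathcal Q$, choose one for which the flat $F=P(Q_0)$ has the largest dimension $k$. Take translates $Q_n$ of $Q$ converging to $Q_0$, and points $x_n\in Q_n$ converging to a point of $Q_0$.

Since $Q_n$ is not flat, $d(\cdot,F)$ is unbounded on $Q_n$. Let $R_n$ be the largest radius such that $Q_n\cap B(x_n,R_n)\subset N_1(F)$. Then $R_n\to\infty$, and there is $y_n\in Q_n$ with $d(x_n,y_n)=R_n$ and $d(y_n,F)=1$.

Translate each configuration by an element of $\Gamma$ so that $y_n$ stays bounded. Keep the notation, but write $F_n$ for the translate of $F$ and $\pi_n$ for the projection to it. Along a subsequence, $y_n\to y$, $Q_n\to Q'\in\mathcal Q$ and $F_n\to F'$. Here $F'$ is a $k$-flat, $y\in Q'$ and $d(y,F')=1$.

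Identify $F_n$ isometrically with $\mathbb R^k$, with origin $\pi_ny_n$, in such a way that these identifications converge. Identify $T_{x_n}Q_n$ isometrically with $\mathbb R^d$ so that $y_n=\exp_{x_n}(R_ne)$ for a fixed unit vector $e$. For $v\in S^{d-1}$ put
$$\phi_n(v)=\big(\pi_n\exp_{x_n}(R_nv)-\pi_nx_n\big)/R_n.$$
The exponential map does not decrease distances. The map $\pi_n$ is 1-Lipschitz and moves the points concerned by at most 1. So
$$|\phi_n(v)|\le1,\qquad|\phi_n(v)-\phi_n(v')|\ge|v-v'|-2/R_n.$$

Let $\phi$ be the pointwise limit of $\phi_n$ along a nonprincipal ultrafilter. Taking $v'=-v$ shows that $|\phi(v)|=1$ and $\phi(-v)=-\phi(v)$. It follows that $\langle\phi(v),\phi(v')\rangle\le\langle v,v'\rangle$, and replacing $v'$ by $-v'$ gives equality. So $\phi$ extends to a linear isometric embedding $\mathbb R^d\to\mathbb R^k$.

The segment in $F_n$ from $0$ to $R_n(\phi_n(v)-\phi_n(e))$ has both endpoints in the convex set $N_1(Q_n)$. In the limit, the ray $\mathbb R_{\ge0}\,\phi(v-e)\subset F'$ lies in $N_1(Q')$. Hence $N_1(Q')$ contains the $d$-dimensional half-space $\phi(\{w:\langle w,e\rangle\le0\})$.

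This half-space is foliated by parallel $(d-1)$-flats $E_t$, $t\ge0$. Each projects to a parallel flat in $Q'$ at distance at most 1. So the convex set $Q'\cap P(E_0)$ contains two distinct parallel $(d-1)$-flats, and therefore has nonempty interior in $Q'$. Since $P(E_0)$ is a subspace, $Q'\subset P(E_0)$.

As $d-1>j$, the set $P(E_0)$ is a flat by (8.1). It contains both $F'$ and $y\notin F'$, so its dimension exceeds $k$. Thus $Q'\in\mathcal Q$ is a flat with $P(Q')\supset P(E_0)$. This contradicts the choice of $k$. ∎

This completes the proof of Theorem C.

## 9. Proof of Corollary D

**Part 1.** The set of boundary points at which $K(\cdot,y)$ has no limit is $\Gamma$-invariant. In rank one, every $\Gamma$-orbit in $\partial X$ is dense [Ba, Chapter III]. By Theorem B(2), this set is therefore dense whenever $\Gamma$ contains $\mathbb F_2\times\mathbb Z$. This covers 3-manifolds with a Seifert piece.

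For examples in every dimension we use the familiar flip construction of graph manifolds. Let $\Sigma_m$ be a compact surface of genus two with $m$ boundary circles. Give it a smooth metric of nonpositive curvature that is a flat cylinder of circumference 1 near each boundary circle. Let $T=(\mathbb R/\mathbb Z)^{n-2}$.

To the $i$-th boundary component of $\Sigma_{n-2}\times T$, glue a copy of $\Sigma_1\times T$ by the isometry that exchanges the boundary circle with the $i$-th circle of $T$. The result is a closed smooth $n$-manifold of nonpositive curvature. The central piece has totally geodesic boundary, so its fundamental group injects, and $\Gamma\supset\mathbb F_2\times\mathbb Z$.

At a point of the central piece, write the tangent space as $\mathbb R^2\oplus\operatorname{span}(f_1,\dots,f_{n-2})$. The holonomy algebra contains $\mathfrak{so}(\mathbb R^2)$, because the central surface is not flat. The $i$-th attached piece contributes an element $u_i\wedge f_i$, with $u_i\in\mathbb R^2$ a unit vector. These elements generate $\mathfrak{so}(n)$, so $X$ is irreducible.

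The space $X$ is not symmetric, since it has flat open subsets but is not flat. By the rank rigidity theorem of Ballmann and Burns–Spatzier [Ba, Chapter IV], an irreducible $X$ of rank at least two is symmetric. So $X$ has rank one.

**Part 2.** In an analytic 3-manifold, the parallel set of a geodesic is a subspace $Y\times\mathbb R$. In rank one it is not all of $X$, so $\dim Y\le1$ and it is a flat. Hence $X$ has isolated flats, and Theorem A applies. ∎
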